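\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\bT}{\bar T}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\udt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Nonlinear stability of Bjorken flow for the Israel--Stewart equations in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bjorken flow [J. D. Bjorken, Phys. Rev. D 27 (1983), 140--151] is the basic model of the expanding matter created in a heavy-ion collision. Within its symmetry class, solutions of the Israel--Stewart equations approach a hydrodynamic attractor [M. P. Heller, M. Spali\'nski, Phys. Rev. Lett. 115 (2015), 072501]. We prove that Bjorken flow is nonlinearly asymptotically stable under small $H^4(\R^3)$ perturbations without any symmetry. Shear and bulk viscosity and a general equation of state are allowed, and the background may start far from equilibrium. For localized perturbations we obtain matching upper and lower time-decay rates. The difficulties are that the expansion amplifies transverse velocities, that diffusion is effective in two directions only, and that the nonlinearity is critical. The proof combines a microlocal symmetrizer, a velocity--stress cross term and the Fourier splitting method.
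\end{abstract}

\section{Introduction}
Simulations of the quark-gluon plasma rest on the relativistic theory of viscous fluids of M\"uller, Israel and Stewart (\cite{IS}), see \cite{Dis} for a mathematical survey. We consider it on Minkowski space, at zero chemical potential, in the form derived by Denicol, Niemi, Moln\'ar and Rischke (\cite{DNMR}):
\begin{equation}\label{IS}
\begin{cases}
D_\mu\mathcal T^{\mu\nu}=0,\qquad \mathcal T^{\mu\nu}=(h+\Pi)u^\mu u^\nu+(P+\Pi)g^{\mu\nu}+\pi^{\mu\nu},\\[1mm]
\dot\Pi+\frac{\Pi}{\tau_\Pi}=-\big(\frac{\zeta}{\tau_\Pi}+a_1\Pi\big)\theta-a_2\,\pi:\sigma+\frac Th\big(a_7\Pi^2+a_8\,\pi:\pi\big),\\[1mm]
\dot\pi+\frac{\pi}{\tau_\pi}=-2\big(\frac{\eta}{\tau_\pi}+a_3\Pi\big)\sigma-a_4\theta\pi-a_5\langle\pi\sigma\rangle-a_6(\pi\omega-\omega\pi)\\
\hspace{5cm}+\frac Th\big(a_9\Pi\pi+a_{10}\langle\pi^2\rangle\big).
\end{cases}
\end{equation}
Here $u$ is the unit timelike velocity, $T=e^\ell$ the temperature, $P=P(T)$ the pressure, and $h=\mathrm dP/\mathrm d\ell>0$ the enthalpy density. The energy density is $\varepsilon=h-P$, and $c_s^2=\mathrm dP/\mathrm d\varepsilon$. The bulk stress $\Pi$ is a scalar, and the shear stress $\pi$ is a symmetric trace-free tensor on $u^\perp$. A dot is the covariant derivative $D_u$ projected to $u^\perp$, and $\langle\cdot\rangle$ is the symmetric trace-free part. If $L$ is the restriction of $Du$ to $u^\perp$, then $\theta=\mathrm{tr}L$, $\sigma=\langle L\rangle$ and $\omega=\frac12(L-L^\top)$. We put $b_\pi=\eta/(h\tau_\pi)$, $b_\Pi=\zeta/(h\tau_\Pi)$ and assume throughout:
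\begin{enumerate}
\item[(A)] The coefficients $c_s^2$, $T\tau_\pi$, $T\tau_\Pi$, $b_\pi$, $b_\Pi$, $a_1,\dots,a_{10}$ are smooth functions of $\ell$, bounded with all their derivatives. The first five have positive lower bounds, $\sup c_s^2<1$, and $(c_s^2)'\in L^1(\R)$.
\end{enumerate}
We also allow models without bulk viscosity. Then $\Pi\equiv0$, its equation is dropped, and $b_\Pi=a_1=a_2=0$. Conformal fluids are of this kind, with $c_s^2=\frac13$ and constant coefficients.

In the region $x^0>|x^3|$ let $x^0=t\cosh y$, $x^3=t\sinh y$ and $x=(x_1,x_2)$, so that $g=-\mathrm dt^2+\mathrm dx^2+t^2\mathrm dy^2$. A \emph{Bjorken flow} (\cite{Bj}) is a solution with $u=\partial_t$ which is invariant under translations of $(x,y)$ and rotations of $x$.

Let us review what is known. Hiscock and Lindblom (\cite{HL}) analyzed the linear stability of equilibria. Bemfica, Disconzi and Noronha (\cite{BDN}) proved local wellposedness with bulk viscosity only, and Disconzi, Hoang and Radosz (\cite{DHR}) showed that large solutions of that model can break down. With shear viscosity, Bemfica, Disconzi, Hoang, Noronha and Radosz (\cite{BDHNR}) obtained causality conditions and local solvability for very regular data. Recently Cordeiro, Speranza, Bemfica, Disconzi and Noronha (\cite{CSBDN}) proved strong hyperbolicity and local wellposedness in Sobolev spaces. For other relativistic viscous models, Sroczinski (\cite{Sr1,Sr2}) constructed global solutions near constant states.

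The stability of Bjorken flow has been studied in physics for a long time. Kouno, Maruyama, Takagi and Saito (\cite{KMTS}) and Denicol, Kodama, Koide and Mota (\cite{DKKM}) considered linearized perturbations. Floerchinger and Wiedemann (\cite{FW}) found that transverse vorticity is amplified, and argued formally that it obeys a two-dimensional Navier--Stokes equation at late times. Heller and Spali\'nski (\cite{HS}) discovered that conformal Bjorken flows converge to a common curve, the hydrodynamic attractor, exponentially in $tT$. Beyond this symmetry class there are numerical results (\cite{Ro}) and linearized results (\cite{AS}), and the behavior of attractors under general flow conditions is recorded as an open question in \cite{BDHNR}. To the best of our knowledge, not even global existence has been proved for inhomogeneous perturbations of a Bjorken flow of \eqref{IS}. We settle this stability problem for small perturbations.

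\subsection{Main results}
Let $E_0=\partial_t$ and $(E_1,E_2,E_3)=\nabla:=(\partial_1,\partial_2,t^{-1}\partial_y)$. Write $u=u^0E_0+v_jE_j$ with $u^0=\sqrt{1+|v|^2}$, and identify $\pi$ with its matrix in the orthonormal basis
\[
e_a=v_aE_0+\Big(\delta_{aj}+\frac{v_av_j}{1+u^0}\Big)E_j,\qquad a=1,2,3,
\]
of $u^\perp$. The unknowns are
\[
U=(\ell,v,q),\qquad q=(q_\Pi,q_\pi)=(\Pi,\pi)/h.
\]
If $M:=(1+q_\Pi)I+q_\pi>0$ and $v$ is small, then \eqref{IS} is a quasilinear system with principal part $\partial_t+A^j(U)\nabla_j$, see Section \ref{S2}. A \emph{symmetrizer} is a smooth, real symmetric, positive definite matrix $S(U,k)$, homogeneous of degree $0$ in $k\in\R^3\setminus\{0\}$, such that $S(U,k)A^j(U)k_j$ is symmetric.

We call a Bjorken flow $\bar U=(\bar\ell,0,\bar q)$ on $[t_0,\infty)$, $t_0>0$, \emph{admissible} if $\bar q(t)\to0$ as $t\to\infty$ and if, near each state $\bar U(t)$, $M>0$ and a symmetrizer exists. The second requirement is the usual hypothesis of the local Cauchy theory. Admissible flows are plentiful.

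\begin{pro}\label{P1}
\begin{enumerate}[i)]
\item There exist $q_*,w_*>0$ such that every Bjorken flow with $|\bar q(t_0)|\le q_*$ and $t_0\bT(t_0)\ge w_*$ is global and admissible. Every Bjorken flow with $\bar q\to0$ is admissible from some time on.
\item Consider the conformal model with the kinetic value $b_\pi=\frac15$, with $a_4=\frac43$, and with all other $a_i=0$. Write $\bar q_\pi=\diag(\frac\vartheta2,\frac\vartheta2,-\vartheta)$. Every Bjorken flow with $t_0\ge\frac13\tau_\pi(\bT(t_0))$ and $0\le\vartheta(t_0)<\frac9{25}$ is global and admissible. For $\frac9{25}<\vartheta<1$ the system is not hyperbolic.
\end{enumerate}
\end{pro}
In ii) the longitudinal pressure is $h(\frac14-\vartheta)$, so even states of negative pressure are covered.

Given an admissible flow, define the inverse Knudsen number and the diffusion length by
\[
w(t)=t\bT(t),\qquad d(t)=\sqrt{t/\bT(t)}.
\]
Both grow at least like a positive power of $t$. For conformal fluids $w\approx d\approx t^{2/3}$. We write
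\[
W=U-\bar U=(\phi,v,Z),\qquad Z=(Z_\Pi,Z_\pi),
\]
and we measure functions on the scale $d$:
\[
\|f\|_{(m)}=\big\|f(d(t)\,\cdot\,,\cdot)\big\|_{H^m(\R^2\times\R)}.
\]
By Sobolev's inequality,
\begin{equation}\label{sob}
\|f\|_{L^p(\mathrm dx\,\mathrm dy)}\le Cd^{2/p}\|f\|_{(2)},\qquad 2\le p\le\infty.
\end{equation}
Fix an integer $N\ge3$ and put
\[
\Y(t)=\|W\|_{(N)}+d\,\|\nabla W\|_{(N)}+w^{1/2}\|Z\|_{(N)}.
\]
The first result gives global existence and asymptotic stability.

\begin{theorem}\label{T1}
Let $\bar U$ be an admissible Bjorken flow. There exists $\epsilon_0>0$ such that, if $\|W_0\|_{H^{N+1}(\R^3)}\le\epsilon_0$, then \eqref{IS} has a unique global solution with $W(t_0)=W_0$ and $W\in C([t_0,\infty);H^{N+1})\cap C^1([t_0,\infty);H^N)$. It satisfies
\begin{equation}\label{main}
\Y(t)\le C\|W_0\|_{H^{N+1}}\,w(t)^{-1/2},\qquad \lim_{t\to\infty}w(t)^{1/2}\Y(t)=0.
\end{equation}
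In particular, $\|W(t)\|_{L^\infty}=o(w^{-1/2})$ and $\|q(t)-\bar q(t)\|_{L^\infty}=o(w^{-1})$.
\end{theorem}

The second result determines the decay rates of localized perturbations.

\begin{theorem}\label{T2}
In the setting of Theorem \ref{T1}, let also $W_0\in L^1(\R^2_x;H^N(\R_y))$. This norm need not be small. Let $2\le p\le\infty$.
\begin{enumerate}[i)]
\item Upper estimates: for all $t\ge t_0$ we have $\Y(t)\le Ct^{-1}$, and hence
\[
\|W(t)\|_{L^p}\le Cd^{2/p}t^{-1},\qquad \|Z(t)\|_{L^p}\le Cd^{2/p}t^{-1}w^{-1/2}.
\]
\item Lower estimates: suppose moreover that $W_0\in L^1(\R^3)$ and that the transverse momentum $\mathcal P=\int t_0(\mathcal T^{01},\mathcal T^{02})(t_0)\dd x\dd y$, with components in the frame $E_\mu$, is not zero. Then for all large $t$,
\[
\|v(t)\|_{L^p}\ge \frac1Cd^{2/p}t^{-1},\qquad \|Z_\pi(t)\|_{L^p}\ge \frac1Cd^{2/p}t^{-1}w^{-1/2}.
\]
\end{enumerate}
\end{theorem}

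\begin{rem}
By Lemma \ref{Lbg}, $\bar q$ equals its Navier--Stokes value, which has size $w^{-1}$, up to $O(w^{-2})$. By Theorem \ref{T1}, all nearby solutions share this leading term, uniformly in space. For conformal fluids, Theorem \ref{T2} gives $\|q-\bar q\|_{L^\infty}\approx t^{-4/3}\approx w^{-2}$ when $\mathcal P\ne0$. So the late-time attraction persists without symmetry, but its rate is algebraic instead of exponential.
\end{rem}

\begin{rem}
The proofs also apply to perturbations independent of $y$, with $\R^2$ in place of $\R^3$. Viscosity is essential already in that class. For a perfect fluid with $v_3=0$, conservation of circulation and of entropy shows that $\mathrm{curl}_x(Tv)/(tu^0h/T)$ is constant along flow lines. If $(\phi,v)$ stayed bounded in $W^{1,\infty}$, this quotient would be $O(\bT)\to0$. Thus no smooth perturbation with nonzero vorticity stays bounded in $W^{1,\infty}$ for all time.
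\end{rem}

\subsection{Main ideas}
The strategy comes from the work of Tu, Wang and Wen (\cite{TWW}) on the two-dimensional inviscid and non-diffusive Oldroyd-B model. There, as in \eqref{IS}, only the stress is damped. They recover dissipation of the velocity from a cross term between its gradient and the stress, in the spirit of \cite{SK}. They then overcome the slow two-dimensional decay by Schonbek's Fourier splitting method (\cite{Sch}).

Three new difficulties arise here. First, the expansion amplifies transverse velocities by the factor $1/\bT$. Second, diffusion in $y$ has the time-integrable coefficient $(tw)^{-1}$, so all decay must come from the two transverse directions. For data in Sobolev spaces the resulting bound on $\|\nabla W\|_{L^\infty}$ is of order $t^{-1}$, which is not integrable. This is the $L^2$ criticality of the two-dimensional Navier--Stokes equations predicted in \cite{FW}. Third, the double shear speed splits when $\pi\ne0$, and the system is not symmetric.

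We construct a symmetrizer which reduces to the natural energy at equilibrium, and we add a cross term adapted to the frequency $\bT(t)$. In the norms $\|\cdot\|_{(N)}$ every error, linear or nonlinear, is then at most $C/t$ times the energy. Splitting at the frequency $R/d(t)$, with $R$ large, absorbs all these errors at once. The exact amplification rate is needed only for the remaining low frequencies, where Duhamel's formula closes without a logarithmic loss.

Section \ref{S2} reformulates the system and proves Proposition \ref{P1}. Section \ref{S3} contains the uniform estimates. Theorems \ref{T1} and \ref{T2} are proved in Sections \ref{S4} and \ref{S5}.

The letters $c,C$ denote positive constants which may depend on the coefficients, $N$ and $\bar U$, but not on $t$. In Theorem \ref{T2} and Section \ref{S5} they may also depend on $W_0$. We often use the identities
\begin{equation}\label{id}
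d^2\bT=t,\qquad d\,\bT=w^{1/2},\qquad d\,w^{1/2}=t.
\end{equation}

\section{Reformulation of the system}\label{S2}
\subsection{The principal part}
With $\mathsf a_a=g(e_a,\dot u)$, the components of the conservation law along $u$ and $e_a$ are
\[
\dot\ell+c_s^2M:L=0,\qquad h(M\mathsf a)_a+e_a(P+\Pi)+\sum_b(D_{e_b}\pi)(e_a,e_b)=0.
\]
Let $J(U)$ be the invertible linear map which sends a variation $\delta U$ to
\[
(\varphi,\mathsf v,\varpi_0,\varpi)=\big(\delta\ell,\ g(e_a,\delta u),\ \delta\Pi/h,\ \delta\pi(e_a,e_b)/h\big),
\]
where $\delta\pi$ is the variation of the spacetime tensor. At $v=0$,
\begin{equation}\label{J}
J\,\delta U=\big(\delta\ell,\ \delta v,\ \delta q+(1+c_s^{-2})q\,\delta\ell\big).
\end{equation}
Write $\Xi=(\varphi,\varpi_0,\varpi)$ and $\beta=b_\pi+a_3q_\Pi$. For $n\in\R^3$ define $\mathbb A(n)(\mathsf v,\Xi)=(\mathfrak b\,\Xi,\mathfrak c\,\mathsf v)$ by
\[
\mathfrak b\,\Xi=M^{-1}\big((\varphi+\varpi_0)n+\varpi n\big),\qquad
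\mathfrak c\,\mathsf v=\begin{pmatrix}c_s^2M:L\\ (b_\Pi+a_1q_\Pi)\theta+a_2q_\pi:\sigma\\ 2\beta\sigma+a_4\theta q_\pi+a_5\langle q_\pi\sigma\rangle+a_6(q_\pi\omega-\omega q_\pi)\end{pmatrix},
\]
where $\theta,\sigma,\omega$ are formed from $L=\mathsf vn^\top$. With $e^\mu=(e_1^\mu,e_2^\mu,e_3^\mu)$, system \eqref{IS} becomes
\begin{equation}\label{sys}
\sum_{\mu=0}^3\big(u^\mu I+\mathbb A(e^\mu)\big)J\,E_\mu U=t^{-1}f_1(U)-Tf_2(U).
\end{equation}
The smooth function $f_1$ collects the connection terms, which come from $D_{E_3}E_0=E_3/t$ and $D_{E_3}E_3=E_0/t$. Moreover
\[
f_2=\big(0,0,Bq+O(|q|^2)\big),\qquad B=B(\ell)=\diag\big((T\tau_\Pi)^{-1},(T\tau_\pi)^{-1}\big).
\]
For small $v$ we can solve \eqref{sys} for $\partial_tU$. This defines $A^j(U)$. At $v=0$, $q=0$ the system is symmetrized by the quadratic form
\[
\bar S(\ell)=c_s^{-2}\varphi^2+|\mathsf v|^2+b_\Pi^{-1}\varpi_0^2+(2b_\pi)^{-1}|\varpi|^2.
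\]
In models without bulk viscosity, $\varpi_0$ is omitted.

Let $|n|=1$, $Q=nn^\top$ and $K=M\mathfrak b\mathfrak c$. For $L=\mathsf vn^\top$ we have $\sigma n=\frac12\mathsf v+\frac16Q\mathsf v$ and
\begin{align*}
\langle q_\pi\sigma\rangle n&=\tfrac14(q_\pi+n\cdot q_\pi n)\mathsf v-\tfrac1{12}(q_\pi Q+Qq_\pi)\mathsf v,\\
(q_\pi\omega-\omega q_\pi)n&=\tfrac12(q_\pi-n\cdot q_\pi n-q_\pi Q+Qq_\pi)\mathsf v.
\end{align*}
Therefore (compare \cite{BDHNR} for $a_6=0$)
\begin{align*}
K={}&\big[\beta+(\tfrac{a_5}4-\tfrac{a_6}2)\,n\cdot q_\pi n\big]I+(\tfrac{a_5}4+\tfrac{a_6}2)q_\pi+\big[\tfrac\beta3+b_\Pi+a_1q_\Pi+c_s^2(1+q_\Pi)\big]Q\\
&+(a_4-\tfrac{a_5}{12}-\tfrac{a_6}2)\,q_\pi Q+(c_s^2+a_2-\tfrac{a_5}{12}+\tfrac{a_6}2)\,Qq_\pi.
\end{align*}
In the decomposition $\R n\oplus n^\perp$ this gives
\begin{equation}\label{block}
M=\begin{pmatrix}M_\parallel&m^\top\\ m&M_\perp\end{pmatrix},\qquad
K=\begin{pmatrix}K_\parallel&\alpha_2m^\top\\ \alpha_1m&K_\perp\end{pmatrix},\qquad K_\perp=K_\perp^\top,
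\end{equation}
where $\alpha_1=a_4+\frac{a_5}6$ and $\alpha_2=c_s^2+a_2+\frac{a_5}6+a_6$.

Strong hyperbolicity of Israel--Stewart systems is studied in \cite{CSBDN}. We need a smooth symmetrizer with a prescribed value at equilibrium, so we give a direct construction.

\begin{lemma}\label{Lsym}
\begin{enumerate}[i)]
\item There is $r_*>0$ and a symmetrizer $S$ on $\{\ell\in\R,\ |v|+|q|\le r_*\}$ with $S((\ell,0,0),k)=\bar S(\ell)$. For $|k|=1$ it is uniformly positive and has bounded derivatives of all orders.
\item A symmetrizer exists near $(\ell,0,q)$ if $M>0$ and, for every unit $n$, the eigenvalues of $M_\perp^{-1}K_\perp$ are less than $\min(\alpha_1,\alpha_2)$ and those of $M^{-1}K$ are positive.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1. We find $\Sigma>0$ such that $\Sigma M^{-1}K$ is symmetric.}

In case i), note that $M=I$ and $K=\diag(c_s^2+\frac43b_\pi+b_\Pi,b_\pi,b_\pi)$ at $q=0$. So for small $q$ the first eigenvalue continues to a simple real eigenvalue $\lambda$ of $M^{-1}K$, and $\lambda M_\perp-K_\perp>0$. Put $\lambda_i=\lambda-\alpha_i$, $\gamma=\alpha_2-\alpha_1$ and
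\[
r=(\lambda M_\perp-K_\perp)^{-1}m,\qquad l=n-\lambda_2r,\qquad \chi=M_\parallel-\lambda_1m\cdot r.
\]
By \eqref{block},
\[
\mathsf K:=KM^{-1}-\alpha_1I=\gamma Q+\mathsf DM^{-1},\qquad \mathsf D=\diag(K_\parallel-\alpha_2M_\parallel,\,K_\perp-\alpha_1M_\perp).
\]
The $n^\perp$ component of $l^\top(\lambda M-K)$ vanishes by the choice of $r$. The remaining component is the Schur complement of a singular matrix, so it vanishes too. Hence $l^\top\mathsf K=\lambda_1l^\top$. Also $\mathsf Dr=\lambda_1M_\perp r-m=\chi n-M(n-\lambda_1r)$, so that $r^\top\mathsf K=(\chi M^{-1}n-n+\lambda_1r)^\top$. The matrix
\[
S_0=M^{-1}+\frac\gamma\chi(nr^\top+rl^\top)
\]
is symmetric, and so is
\[
S_0\mathsf K=M^{-1}\mathsf DM^{-1}+\gamma(M^{-1}Q+QM^{-1})+\frac\gamma\chi\big(\lambda_1(nr^\top+rl^\top)-Q\big).
\]
We take $\Sigma=MS_0M$, which equals $I$ at $q=0$. For small $q$ it is positive, and the eigenvalues of $M^{-1}K$ are real and positive.

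In case ii), put $\mathsf B=M_\perp^{-1}K_\perp$ and $m_0=M_\parallel-m\cdot M_\perp^{-1}m>0$. Then
\[
\Phi^{-1}M^{-1}K\Phi=\begin{pmatrix}*&m_0^{-1}m^\top(\alpha_2-\mathsf B)\\ (\alpha_1-\mathsf B)M_\perp^{-1}m&\mathsf B\end{pmatrix},\qquad \Phi=\begin{pmatrix}1&0\\-M_\perp^{-1}m&I\end{pmatrix}.
\]
Since $\mathsf B$ is self-adjoint for $M_\perp$, we can take
\[
\Sigma=\Phi^{-\top}\diag\big(m_0,\ M_\perp(\alpha_2-\mathsf B)(\alpha_1-\mathsf B)^{-1}\big)\Phi^{-1}.
\]
The positivity of the eigenvalues of $M^{-1}K$ has not been used so far.

\emph{Step 2. The rest frame.} Let $\mathsf A=\mathfrak b\mathfrak c=M^{-1}K$ and $\Xi_0=\Xi-\mathfrak c\mathsf A^{-1}\mathfrak b\,\Xi$. The map $\mathbb A(n)$ acts by $(\mathsf v,\mathfrak b\,\Xi,\Xi_0)\mapsto(\mathfrak b\,\Xi,\mathsf A\mathsf v,0)$. It is therefore self-adjoint for the positive form
\[
S_1(n)=\Sigma\mathsf v\cdot\mathsf v+\Sigma\mathsf A^{-1}\mathfrak b\,\Xi\cdot\mathfrak b\,\Xi+|\Xi_0|_{\bar S}^2.
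\]
In case i) at $q=0$, $\Sigma=I$ and $\mathfrak b$ is the $\bar S$-adjoint of $\mathfrak c$, so $S_1=\bar S$. We extend $S_1$ with degree $0$ in $n$. It is real analytic in $n$, $q$ and the values of the coefficients. In particular it extends holomorphically to complex $n$ near the unit sphere, and $\mathbb AS_1^{-1}$ remains symmetric there.

\emph{Step 3. The frame $E_\mu$.} This is a perturbative case of the change of time direction in \cite{Me2}. For $|k|=1$ put $n(z)=ze^0+k_je^j=k+O(|v|)$ and
\[
\mathbb L(z)=(u^0z+v\cdot k)I+\mathbb A(n(z))=\mathbb L_0(z+\tilde A),\qquad \tilde A=JA^jk_jJ^{-1},
\]
where $\mathbb L_0=u^0I+\mathbb A(e^0)$. Take a circle centered at $0$ which encloses the spectrum of $-\mathbb A(k)$. For small $v$ define
\[
H=\frac1{2\pi i}\oint\mathbb L(z)^{-1}S_1(n(z))^{-1}\dd z.
\]
The integrand is symmetric because $\mathbb LS_1^{-1}$ is, and $H$ is real. Since $S_1(n(z))^{-1}$ is holomorphic in the disc,
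\[
\tilde AH=-\frac1{2\pi i}\oint z\,\mathbb L(z)^{-1}S_1(n(z))^{-1}\dd z
\]
is symmetric as well. At $v=0$ we have $H=S_1(k)^{-1}$, so $H>0$ for small $v$. Then $S=J^\top H^{-1}J$ is a symmetrizer. The bounds in i) are uniform in $\ell$ because, by (A), the coefficients range over a compact set on which the construction applies.
\end{proof}

\subsection{The background flow}
For a Bjorken flow, $\theta=1/t$, $\sigma=\frac1{3t}\diag(-1,-1,2)$ and $\omega=0$. Hence
\begin{equation}\label{ode}
\bar\ell'=-\frac{c_s^2}{t}M_{33},\qquad
\bar q'=-\bT\big(B\bar q+O(|\bar q|^2)\big)-(b_\Pi\theta,2b_\pi\sigma)+t^{-1}O(|\bar q|),
\end{equation}
where the $O$-terms are smooth functions of $(\bar\ell,\bar q)$.

We use the following comparison principle several times. Suppose that $Y\ge0$, $G>0$, $|G'|\le3G/t$ and $w\ge6/c$ on an interval starting at $s$. Then
\begin{equation}\label{comp}
Y'+c\bT Y\le A\bT G\quad\Longrightarrow\quad Y(t)\le\Big(\frac{Y(s)}{G(s)}+\frac{2A}c\Big)G(t).
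\end{equation}
Indeed, $(Y/G)'+\frac c2\bT\,Y/G\le A\bT$.

\begin{lemma}\label{Lbg}
Suppose that $\bar q\to0$. Then $c\le-t\bT'/\bT\le1-c$ for large $t$, and
\begin{gather*}
|\bar q|\le\frac Cw,\qquad |\bar q'|\le\frac C{tw},\qquad \bar q=-\frac{(\zeta\theta,2\eta\sigma)}{\bar h}+O(w^{-2}),\\
t\bar h\approx\bT,\qquad \int_{t_0}^tw^{-1/2}\dd s\le Cd(t).
\end{gather*}
The functions $t^{-1}w^{-1/2}$ and $\mu(t):=(tw)^{-1}+t^{-1}|(c_s^2)'(\bar\ell)|$ are integrable on $[t_0,\infty)$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{ode} and (A). So $w$ and $d$ eventually increase, $ct^c\le w\le Ct$, and eventually $td'/d\ge\frac12$. As $w^{-1/2}=d/t$, this gives the integral bound. It also gives the integrability statements, since $\mathrm dt/t\approx-\mathrm d\bar\ell$ for large $t$.

For large $t$ we have $|\bar q|'+c\bT|\bar q|\le C\bT/w$, so \eqref{comp} yields $|\bar q|\le C/w$. Differentiating \eqref{ode} then gives $|\bar q'|'+c\bT|\bar q'|\le C\bT/(tw)$, and \eqref{comp} bounds $\bar q'$. Inserting both bounds in \eqref{ode} gives the expansion of $\bar q$. Finally, $(\log(t\bar h/\bT))'=t^{-1}+c_s^{-2}\bar\ell'=O((tw)^{-1})$ is integrable.
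\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
i) Take $q_*<r_*$ small. While $|\bar q|\le q_*$, \eqref{ode} gives $tw'\ge cw$ and $|\bar q|'\le\bT(C/w-c|\bar q|)$. So the region $\{|\bar q|\le q_*,\ w\ge w_*\}$ is invariant if $w_*$ is large. In this region the flow is global, $\bar q\to0$, and Lemma \ref{Lsym} i) applies. By Lemma \ref{Lbg}, every flow with $\bar q\to0$ enters it.

ii) With $\tilde w=t/\tau_\pi$, equations \eqref{ode} read
\[
t\vartheta'=\tfrac4{15}-\tilde w\vartheta-\tfrac43\vartheta^2,\qquad t\tilde w'=\tfrac13(2+\vartheta)\tilde w.
\]
The region $\{0\le\vartheta<\frac9{25},\ \tilde w\ge\frac13\}$ is invariant, and there $\tilde w\to\infty$ and $\vartheta\to0$. We have $\alpha_1=\frac43$, $\alpha_2=\frac13$, $K_\perp=\frac15I$ and $M\ge\frac{16}{25}I$. So the eigenvalues of $M_\perp^{-1}K_\perp$ are at most $\frac5{16}<\frac13$, and $M^{-1}K$ has real spectrum by Step 1 above. Put $a=n\cdot\bar q_\pi n+\vartheta\in[0,\frac32\vartheta]$. Then $K_\parallel=\frac35+\frac53(a-\vartheta)$ and $|m|^2=a(\frac32\vartheta-a)$, whence
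\[
5\det K=\tfrac15K_\parallel-\tfrac49|m|^2\ge\tfrac3{25}-\tfrac\vartheta3+\tfrac a3(1-2\vartheta)>0.
\]
By continuity from $\vartheta=0$ the spectrum is positive, and Lemma \ref{Lsym} ii) applies. If $\frac9{25}<\vartheta<1$ and $n=(0,0,1)$, then $M^{-1}K$ has the negative eigenvalue $(\frac35-\frac53\vartheta)/(1-\vartheta)$, so $\mathbb A(n)$ has non-real eigenvalues.
\end{proof}

\subsection{The equation for the perturbation}
From now on $\bar U$ is admissible. We write $X=(\phi,v)$ and $\bar BW=(0,0,B(\bar\ell)Z)$. By Lemma \ref{Lsym} i), compactness and a partition of unity, there is $r_0>0$ such that the system is defined and has a symmetrizer whenever $|U-\bar U(t)|\le r_0$ for some $t\ge t_0$.

\begin{lemma}\label{Leq}
For $|W|\le r_0$, system \eqref{IS} is equivalent to
\begin{gather}
\partial_tW+A^j(\bar U)\nabla_jW+\bT\bar BW=\mathcal C(t)W+\mathcal N,\label{W}\\
\mathcal N=-\big(A^j(U)-A^j(\bar U)\big)\nabla_jW+t^{-1}F_1(t,W)W+\bT F_2(t,W)Z.\label{N}
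\end{gather}
Here $F_i(t,0)=0$, and all $W$-derivatives of $F_i$ are bounded uniformly in $t$. Moreover $|\mathcal C(t)|\le C/t$, and the block of $\mathcal C$ mapping $X$ to $X$ is
\begin{equation}\label{CXX}
\mathcal C_{XX}=t^{-1}\diag(0,c_s^2,c_s^2,c_s^2-1)+O(\mu).
\end{equation}
\end{lemma}
\begin{proof}
We linearize \eqref{sys} at $\bar U$. The term $-Tf_2$ contributes only to the $q$-rows, where it gives $-\bT BZ+O(t^{-1})W$ because $\bT|\bar q|\le C/t$. The other terms of order zero come from $t^{-1}f_1$ and from the variation of the matrix multiplying $\bar U'$. They are $O(t^{-1})W$. By Lemma \ref{Lbg} they change by $O((tw)^{-1})W$ if we replace $\bar q$ by $0$ and $\bar U'$ by $(-c_s^2/t,0,0)$.

After this replacement, the $XX$ block is that of the perfect fluid equations $\dot\ell+c_s^2\theta=0$, $\mathsf a_a+e_a\ell=0$. To first order in $v$,
\[
\theta=t^{-1}+\dv v,\qquad \mathsf a=\partial_tv+t^{-1}(0,0,v_3),\qquad e_a=\nabla_a+v_a\partial_t.
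\]
Their linearization is therefore
\[
\partial_t\phi+c_s^2\dv v=-t^{-1}(c_s^2)'\phi,\qquad \partial_tv+\nabla\phi=t^{-1}\big(c_s^2v-(0,0,v_3)\big).
\]
By \eqref{J}, multiplication by $J(\bar U)^{-1}$ leaves the $X$-rows unchanged. This proves \eqref{CXX}.

When \eqref{sys} is solved for $\partial_tU$, the relaxation term has the form $\bT F(t,W)(\bar q+Z)$ with a smooth matrix $F$. Taylor's formula and $\bT|\bar q|\le C/t$ then give \eqref{N}.
\end{proof}

We use the standard local theory of quasilinear systems with a smooth symmetrizer, in the following form. It applies because $N+1>\frac52$ and $W=0$ is a solution.

\begin{pro}[{\cite[Chapter 7]{Me1}, \cite[Chapter 5]{Ta}}]\label{Ploc}
For $W_0\in H^{N+1}$ with $\|W_0\|_{L^\infty}<r_0/2$, equation \eqref{W} has a unique maximal solution in $CH^{N+1}\cap C^1H^N$. It extends past any finite time up to which $\|W\|_{H^{N+1}}$ is bounded and $\|W\|_{L^\infty}\le r_0/2$. On a bounded interval $[t_0,t_1]$ we have $\|W(t)\|_{H^{N+1}}\le C(t_1)\|W_0\|_{H^{N+1}}$, as long as $\|W\|_{H^{N+1}}\le1$ and $\|W\|_{L^\infty}\le r_0/2$.
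\end{pro}

\section{Uniform regularity}\label{S3}
The key to Theorem \ref{T1} is the following a priori estimate.

\begin{pro}\label{Pap}
There exist $\delta\in(0,1]$ and $C_*>0$, independent of $t_*$, with the following property. If a solution on $[t_0,t_*]$ satisfies
\begin{equation}\label{boot}
\sup_{t_0\le t\le t_*}w^{1/2}\Y\le\delta,
\end{equation}
then $\sup_{t_0\le t\le t_*}w^{1/2}\Y\le C_*\|W_0\|_{H^{N+1}}$.
\end{pro}

The proof is divided into Lemmas \ref{L1}, \ref{L2} and \ref{L3}. We work with a large time $t_1$, which is increased finitely many times and does not depend on $\delta$ or on the solution. We then take $\delta$ so small that \eqref{boot} implies $\|W\|_{L^\infty}\le r_0/2$, and $\|W\|_{H^{N+1}}\le1$ for $t\le t_1$. Proposition \ref{Ploc} gives
\begin{equation}\label{short}
\Y(t)\le C\|W_0\|_{H^{N+1}}\qquad\text{for } t\le\min(t_1,t_*).
\end{equation}
For $t\ge t_1$, it follows from \eqref{boot}, \eqref{sob}, \eqref{id}, \eqref{W} and Lemma \ref{Lbg} that
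\begin{equation}\label{Linf}
\|W\|_{L^\infty}+|\bar q|\le Cw^{-1/2},\qquad \|\nabla U\|_{L^\infty}+\|\partial_tU\|_{L^\infty}\le C/t.
\end{equation}
So for $t\ge t_1$ we may use the symmetrizer $S$ of Lemma \ref{Lsym} i). We write $\bar S=\bar S(\bar\ell)$.

Let $(\xi,\kappa)$ be dual to $(x,y)$, so that $\nabla$ has the symbol $ik$ with $k=(\xi,\kappa/t)$. Functions of $k$ are identified with Fourier multipliers. The norm and inner product of $L^2(\mathrm dx\,\mathrm dy)$ are $\|\cdot\|$ and $(\cdot,\cdot)$. The dissipation rate is
\[
\rho=\frac{\bT|k|^2}{\bT^2+|k|^2}.
\]

\begin{lemma}\label{L1}
Assume \eqref{boot}. For $t_1\le t\le t_*$ there are quadratic forms $\mathcal H_t(V)\approx\|V\|^2$ such that every solution $V=(V_\phi,V_v,V_Z)\in CL^2$ of
\begin{equation}\label{V}
\partial_tV+A^j(U)\nabla_jV+\bT\bar BV=G,\qquad G\in L^1_tL^2,
\end{equation}
satisfies
\[
\udt\mathcal H_t(V)+c\big(\bT\|V_Z\|^2+\|\rho^{1/2}V\|^2\big)\le\frac Ct\|V\|^2+C\|G\|\|V\|.
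\]
The constants do not change when $t_1$ is increased.
\end{lemma}
\begin{proof}
By Friedrichs' mollification lemma we may assume that $V$ is smooth in space.

\emph{Step 1. The symmetrizer.} Expand $S(U,k)=\sum_is_i(U)H_i(k)$ in real spherical harmonics, extended with degree $0$. The symmetric matrices $s_i$ and their derivatives decay rapidly in $i$. Let $\mathcal S$ be the self-adjoint part of the operator $\sum_is_i(U)H_i$. By \eqref{Linf}, Lemma \ref{Lsym} i) and $|\partial_tk|\le|k|/t$,
\begin{equation}\label{Sop}
\|\mathcal S-\bar S\|_{L^2\to L^2}\le Cw^{-1/2},\qquad \|\partial_t\mathcal S\|_{L^2\to L^2}\le C/t.
\end{equation}
Calder\'on's commutator theorem (\cite{Ca}) states that, for a Lipschitz function $a$ and a multiplier $H$ which is homogeneous of degree $0$ and smooth on the sphere,
\begin{equation}\label{cal}
\|[H,a]\nabla_jf\|\le C\|H\|_{C^{m_1}(\mathbb S^2)}\|\nabla a\|_{L^\infty}\|f\|
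\end{equation}
with a fixed integer $m_1$. The constant does not depend on $t$, as one sees in the variables $(x,ty)$.

Expand also $SA^jk_j=|k|\sum_i\tilde s_i(U)H_i(k)$, where the $\tilde s_i$ are real symmetric. By \eqref{cal}, $\mathcal SA^j\nabla_j$ differs from $\mathcal Q=\sqrt{-1}\sum_i\tilde s_i(U)H_i|k|$ by an operator of norm $O(1/t)$. By \eqref{cal} again, $\mathcal Q+\mathcal Q^*=\sqrt{-1}\sum_i[\tilde s_i(U),H_i|k|]$ has norm $O(1/t)$. Hence $|\re(\mathcal SA^j\nabla_jV,V)|\le Ct^{-1}\|V\|^2$. Next, \eqref{Sop} gives
\[
\re(\mathcal S\bT\bar BV,V)\ge c\bT\|V_Z\|^2-C\bT w^{-1/2}\|V_Z\|\|V\|.
\]
Since $\bT/w=1/t$, Young's inequality yields
\begin{equation}\label{E0}
\udt(\mathcal SV,V)+c\bT\|V_Z\|^2\le\frac Ct\|V\|^2+C\|G\|\|V\|.
\end{equation}

\emph{Step 2. The cross term.} Let $\bar A^j=A^j(\bar\ell,0,0)$ and $\tilde G=G-(A^j(U)-\bar A^j)\nabla_jV$. With $V_Z=(V_\Pi,V_\pi)$, and with coefficients evaluated at $\bar\ell$, equation \eqref{V} contains
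\[
\begin{cases}
\partial_tV_\phi+c_s^2\dv V_v=\tilde G_\phi,\\
\partial_tV_v+\nabla(V_\phi+V_\Pi)+\dv V_\pi=\tilde G_v,\\
\partial_tV_\pi+\tau_\pi^{-1}V_\pi+2b_\pi\langle\nabla V_v\rangle=\tilde G_\pi.
\end{cases}
\]
Put $\mathsf m=\bT/(\bT^2+|k|^2)$ and
\[
I(V)=\re(\mathsf m\langle\nabla V_v\rangle,V_\pi)+\eta_1\re(\mathsf m\nabla V_\phi,V_v)=:(\mathcal KV,V).
\]
The self-adjoint multiplier $\mathcal K$ satisfies $|\mathcal K|\le C$, $|\partial_t\mathcal K|\le C/t$ and $|k||\mathcal K|\le C\rho$. We also have
\[
|\langle a\otimes k\rangle|^2\ge\tfrac12|k|^2|a|^2\quad(a\in\mathbb C^3),\qquad \rho\le\bT,\qquad \bT\mathsf m|k|\le(\bT\rho)^{1/2}.
\]
Consequently
\begin{align*}
\udt I\le{}&-(b_\pi-C\eta_1)\|\rho^{1/2}V_v\|^2-\eta_1\|\rho^{1/2}V_\phi\|^2+C\bT^{1/2}\|V_Z\|\|\rho^{1/2}V\|\\
&+Ct^{-1}\|V\|^2+2|(\mathcal KV,\tilde G)|.
\end{align*}
Integrating by parts and using \eqref{Linf}, we find
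\[
|(\mathcal KV,\tilde G)|\le C\|G\|\|V\|+Ct^{-1}\|V\|^2+Cw^{-1/2}\|\rho V\|\|V\|,
\]
and $w^{-1/2}\|\rho V\|\le t^{-1/2}\|\rho^{1/2}V\|$. For a fixed small $\eta_1$ this gives
\begin{equation}\label{I}
\udt I+c\|\rho^{1/2}V\|^2\le C\bT\|V_Z\|^2+\frac Ct\|V\|^2+C\|G\|\|V\|.
\end{equation}
The lemma follows from \eqref{E0} and \eqref{I}, with $\mathcal H_t=(\mathcal SV,V)+\eta_2I$ and $\eta_2$ small.
\end{proof}

Next we reduce the whole solution to its low-frequency part. From now on a hat denotes the Fourier transform in $x$ only. For a constant $R$, chosen in the next proof, put
\[
\mathcal L(t)=\frac1{d}\Big(\int_{|\xi|\le R/d}\|\hat W(t,\xi)\|_{H^N_y}^2\dd\xi\Big)^{1/2}.
\]

\begin{lemma}\label{L2}
Assume \eqref{boot}. Let $f>0$ satisfy $-1\le tf'/f\le0$, and suppose that $\mathcal L\le Af$ on $[s,t_*]$, where $s\ge t_1$. Then
\[
\Y(t)\le C(s/t)^{3/2}\Y(s)+CAf(t),\qquad s\le t\le t_*,
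\]
with $C$ independent of $s$, $A$ and $f$.
\end{lemma}
\begin{proof}
Let $\Gamma=(d\partial_1,d\partial_2,\partial_y)$ and $\tn{F}=\|F\|_{(N)}+d\|\nabla F\|_{(N)}$. Then $\|F\|_{(m)}\approx\sum_{|\alpha|\le m}d^{-1}\|\Gamma^\alpha F\|$. Since $d\nabla=(\Gamma_1,\Gamma_2,w^{-1/2}\Gamma_3)$, we also have
\begin{equation}\label{der}
d\|\nabla F\|_{(m-1)}\le C\|F\|_{(m)}.
\end{equation}
By dilation, the usual product and composition estimates hold in $\|\cdot\|_{(N)}$ and $\tn{\cdot}$, uniformly in $t$. As $N\ge3$, so does the commutator estimate
\begin{equation}\label{com}
d^{-1}\|[\Gamma^\alpha,a]F\|\le C\|a\|_{(N)}\|F\|_{(N-1)},\qquad|\alpha|\le N.
\end{equation}

We apply Lemma \ref{L1} to $V=d^{-1}\Gamma^\alpha W$ and $V=\Gamma^\alpha\nabla_iW$, for $|\alpha|\le N$ and $i=1,2,3$. Let $\mathcal E\approx\tn{W}^2$ be the sum of the forms $\mathcal H_t(V)$. The sources $G$ consist of three kinds of terms.
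\begin{itemize}
\item Time derivatives of the weights $d$ and $t^{-1}$ contribute at most $Ct^{-1}\tn{W}$.
\item The terms of order zero in \eqref{W} and \eqref{N} contribute at most $Ct^{-1}\tn{W}+C\bT\tn{W}\,\tn{Z}$.
\item The terms $d^{-1}[\Gamma^\alpha,A^j]\nabla_jW$, $[\Gamma^\alpha,A^j]\nabla_j\nabla_iW$ and $\Gamma^\alpha(\nabla_iA^j\,\nabla_jW)$ contribute at most $Cd^{-1}\tn{W}^2$. Here we use \eqref{der}, and \eqref{com} with $a=A^j(U)-A^j(\bar U)$.
\end{itemize}
By \eqref{boot} and \eqref{id}, $d^{-1}\tn{W}\le1/t$ and $\bT\tn{W}^2\le1/t$. So, by Young's inequality, $\bT\tn{W}^2\tn{Z}$ is absorbed by the damping $c\bT\tn{Z}^2$ up to $C\mathcal E/t$. We obtain
\begin{equation}\label{en}
\mathcal E'+c\sum_V\|\rho^{1/2}V\|^2\le\frac{C_0}t\mathcal E.
\end{equation}

Now we split the frequencies. If $|k|\ge R/d$, then $\rho\ge\frac1{2t}\min(w,R^2)$. We fix $R$ large in terms of the constants in \eqref{en}, and then $t_1$ so large that $w\ge R^2$. The part of each $V$ with $|k|\le R/d$ has norm at most $C\mathcal L$. Hence
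\[
\mathcal E'+\frac3t\mathcal E\le\frac Ct\mathcal L^2.
\]
We multiply by $t^3$, integrate, and use that $tf(t)$ is nondecreasing. This gives
\begin{equation}\label{Wb}
\tn{W(t)}\le C(s/t)^{3/2}\Y(s)+CAf(t).
\end{equation}

Finally we use the $Z$-rows of \eqref{W}. For $t_1$ large, the damping absorbs $\bT F_2Z$ and the time derivatives of the weights, so
\[
\udt\|Z\|_{(N)}+c\bT\|Z\|_{(N)}\le Cd^{-1}\tn{W}=C\bT w^{-1/2}\tn{W}.
\]
By \eqref{comp}, $w^{1/2}\|Z\|_{(N)}$ also obeys the bound \eqref{Wb}.
\end{proof}

It remains to estimate the low frequencies. This is where the exact form of \eqref{CXX} matters.

\begin{lemma}\label{L3}
Assume \eqref{boot}. For $t_0\le t\le t_*$ and almost every $\xi$,
\begin{equation}\label{hat}
\|\hat W(t,\xi)\|_{H^N_y}\le\frac C{\bT(t)}\Big(\|\hat W_0(\xi)\|_{H^N_y}+\int_{t_0}^tw^{1/2}\Y^2\dd s\Big).
\end{equation}
Consequently, with $\iota(t)^2=\int_{|\xi|\le R/d}\|\hat W_0(\xi)\|_{H^N_y}^2\dd\xi$,
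\begin{equation}\label{low}
\mathcal L(t)\le Cw^{-1/2}\iota(t)+\frac Ct\int_{t_0}^tw^{1/2}\Y^2\dd s.
\end{equation}
\end{lemma}
\begin{proof}
For $(\xi,\kappa)\ne0$ let $\mathcal G(t,s)$ be the Green matrix of
\[
a'+iA^j(\bar U)k_ja+\bT\bar Ba=\mathcal C(t)a.
\]
We claim that, uniformly in the frequency,
\begin{equation}\label{green}
|\mathcal G(t,s)|\le C\,\bT(s)/\bT(t),\qquad t\ge s\ge t_0.
\end{equation}
Put $\mathsf e=S(\bar U,k)a\cdot\bar a$. On $[t_0,t_1]$ we use the symmetrizer given by admissibility and get $\mathsf e'\le C\mathsf e$. For $t\ge t_1$, Lemmas \ref{Lsym} and \ref{Lbg} give
\[
S(\bar U,k)-\bar S=O(w^{-1}),\qquad \udt\big(S(\bar U,k)-\bar S\big)=O((tw)^{-1}).
\]
The diagonal matrix $\udt\bar S$ is $O(\mu)$ on the $X$ block and $O(1/t)$ on the $Z$ block. The term $iA^jk_j$ does not contribute to $\mathsf e'$. So \eqref{CXX} yields
\[
\mathsf e'\le\frac{2c_s^2}t|a_v|^2-c\bT|a_Z|^2+\frac Ct|a_Z||a|+C\mu|a|^2\le\Big(-\frac{2\bT'}{\bT}+C\mu\Big)\mathsf e.
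\]
In the last step we used $(t^2\bT)^{-1}\le\mu$, $|a_v|^2\le(1+C/w)\mathsf e$ and \eqref{ode}. Since $\mu$ is integrable, \eqref{green} follows.

The space $H^N(\R_y)$ is an algebra, and $\|F\|_{L^2_xH^N_y}\le Cd\|F\|_{(N)}$. Hence \eqref{N} and \eqref{id} give
\begin{equation}\label{NL1}
\|\mathcal N\|_{L^1_xH^N_y}\le Cd^2\|W\|_{(N)}\big(\|\nabla W\|_{(N)}+t^{-1}\|W\|_{(N)}+\bT\|Z\|_{(N)}\big)\le Cd\,\Y^2.
\end{equation}
Duhamel's formula, \eqref{green}, \eqref{NL1} and $d\,\bT=w^{1/2}$ prove \eqref{hat}. Integration over the disc $|\xi|\le R/d$ gives \eqref{low}.
\end{proof}

\subsection*{Proof of Proposition \ref{Pap}}
Let $\mathcal M=\sup_{[t_0,t_*]}w^{1/2}\Y$ and $\epsilon=\|W_0\|_{H^{N+1}}$. By \eqref{low}, Lemma \ref{Lbg} and $d/t=w^{-1/2}$,
\[
\mathcal L(t)\le C\epsilon w^{-1/2}+\frac{C\mathcal M^2}t\int_{t_0}^tw^{-1/2}\dd s\le C(\epsilon+\mathcal M^2)w^{-1/2}.
\]
We apply Lemma \ref{L2} with $s=t_1$ and $f=w^{-1/2}$, and use \eqref{short}. This gives $\mathcal M\le C\epsilon+C\delta\mathcal M$, where $C$ does not depend on $\delta$. It suffices to take $C\delta\le\frac12$.\qed

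\section{Global existence and uniqueness}\label{S4}
We now prove Theorem \ref{T1}. Choose $\epsilon_0$ so that $C_*\epsilon_0\le\delta/2$ and $w^{1/2}\Y\le\delta/2$ at $t=t_0$. Let $W$ be the unique maximal solution from Proposition \ref{Ploc}. The function $\Y$ is continuous. By Proposition \ref{Pap}, $w^{1/2}\Y$ cannot reach $\delta$, so
\[
w^{1/2}\Y\le C_*\|W_0\|_{H^{N+1}}
\]
throughout the life span. On bounded time intervals $\Y$ controls $\|W\|_{H^{N+1}}$, and $\|W\|_{L^\infty}\le r_0/2$. Hence the solution is global.

Let $\Lambda=\limsup_{t\to\infty}w^{1/2}\Y\le C_*\epsilon_0$. Since $d\to\infty$, we have $\iota(t)\to0$. For the same reason, a bounded time interval contributes nothing to the limit of $d^{-1}\int_{t_0}^tw^{1/2}\Y^2\dd s$. So \eqref{low} and Lemma \ref{Lbg} give $\limsup w^{1/2}\mathcal L\le C\Lambda^2$. Lemma \ref{L2}, with $f=w^{-1/2}$ and $s$ large, then gives $\Lambda\le C\Lambda^2$. For small $\epsilon_0$ this forces $\Lambda=0$, which proves \eqref{main}. The $L^\infty$ statements follow from \eqref{sob}.\qed

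\section{Decay estimates for localized perturbations}\label{S5}
In this section we prove Theorem \ref{T2}.

\subsection{Upper time-decay estimates}
\begin{lemma}\label{Lup}
Under the assumptions of Theorem \ref{T2}, for all $t\ge t_0$ and almost every $\xi$,
\begin{equation}\label{up}
\Y(t)\le Ct^{-1},\qquad \|\hat W(t,\xi)\|_{H^N_y}\le C/\bT(t).
\end{equation}
\end{lemma}
\begin{proof}
We now have $\iota\le C/d$, so the first term in \eqref{low} is at most $C/t$. We first prove a weaker rate. Let $\mathcal M_1=\sup_{[t_0,t_*]}t^{7/8}\Y$. By \eqref{main} and \eqref{low},
\[
\mathcal L(t)\le\frac Ct+\frac{C_1\epsilon_0}t\int_{t_0}^t\Y\dd s\le(C+8C_1\epsilon_0\mathcal M_1)\,t^{-7/8},
\]
where $C_1$ does not depend on $W_0$. For small $\epsilon_0$, Lemma \ref{L2} with $f=t^{-7/8}$ shows that $\mathcal M_1\le C$, uniformly in $t_*$.

Since $w\le Ct$, it follows that $w^{1/2}\Y^2\le Ct^{-5/4}$ is integrable. So \eqref{hat} gives the second bound in \eqref{up}, and \eqref{low} gives $\mathcal L\le C/t$. Lemma \ref{L2} with $f=t^{-1}$ gives the first bound.
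\end{proof}
Together with \eqref{sob}, this proves part i).

\subsection{Lower time-decay estimates}
We need two more facts about the stress. Let $\nu(t)=b_\pi\tau_\pi\approx1/\bT$ be the kinematic viscosity of the background.

\begin{lemma}\label{Lst}
Under the assumptions of Theorem \ref{T2}, for $t\ge t_1$,
\begin{gather}
\|Z_\pi+2\nu\langle\nabla v\rangle\|_{(N-1)}\le C(tw)^{-1},\label{NS}\\
\|\hat Z(s,\xi)\|_{L^2_y}+\big\||W(s)|^2\big\|_{L^1_xL^2_y}\le C\bT(s)^{-1}w(s)^{-1/2},\label{Zhat}
\end{gather}
where \eqref{Zhat} holds for $t_0\le s\le t$ and almost every $|\xi|\le1/d(t)$.
\end{lemma}
\begin{proof}
Put $\Theta=Z_\pi+2\nu\langle\nabla v\rangle$. By \eqref{W} and $A^j(\bar U)-\bar A^j=O(w^{-1})$,
\[
\partial_t\Theta+\tau_\pi^{-1}\Theta=2\partial_t(\nu\langle\nabla v\rangle)+O(w^{-1})\nabla W+(\mathcal CW+\mathcal N)_\pi.
\]
We have $\|\mathcal N\|_{(N)}\le C\Y^2/d\le C\Y/t$ and $\|\partial_tv\|_{(N)}\le C\Y/d$. By \eqref{der} and $\nu/d^2\approx1/t$, the right-hand side is bounded in $\|\cdot\|_{(N-1)}$ by $C\Y/t\le C\bT/(tw)$. So \eqref{comp} gives \eqref{NS}.

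The quadratic term in \eqref{Zhat} is at most $Cd^2\Y^2\le C/(s\bT)$, which suffices. For $s\le t_1$ the bound on $\hat Z$ follows from \eqref{up}. For $t_1\le s\le t$ we have $|\xi|\le1/d(s)$. Then \eqref{W}, \eqref{NL1} and \eqref{up} give
\[
\partial_s\|\hat Z\|_{L^2_y}+c\bT\|\hat Z\|_{L^2_y}\le C(|\xi|+s^{-1})\|\hat W\|_{H^1_y}+Cd\,\Y^2\le Cw^{-1/2}.
\]
We conclude by \eqref{comp} with $G=\bT^{-1}w^{-1/2}$.
\end{proof}

\begin{lemma}\label{Llow}
Under the assumptions of Theorem \ref{T2} ii), for all large $t$,
\[
\|v\|_{L^p}\ge c\,d^{2/p}t^{-1},\qquad \|\langle\nabla v\rangle\|_{L^p}\ge c\,d^{2/p-1}t^{-1}.
\]
\end{lemma}
\begin{proof}
In this proof $i,j\in\{1,2\}$. Since $\partial_i$ is a Killing field,
\begin{equation}\label{cons}
\partial_t(t\mathcal T^{0i})+t\partial_j\mathcal T^{ji}+\partial_y\mathcal T^{3i}=0.
\end{equation}
The matrix $\bar q_\pi$ is diagonal and its first two entries are equal. So, for some scalar function $P_*$,
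\begin{equation}\label{exp}
\begin{gathered}
\mathcal T^{0i}=\bar h\big((1+O(w^{-1}))v_i+O(|W|^2)\big),\qquad \mathcal T^{3i}=\bar h\big(Z_{\pi,3i}+O(|W|^2)\big),\\
\mathcal T^{ji}=P_*\delta_{ji}+\bar h\big(Z_{\pi,ji}+O(|W|^2)\big),
\end{gathered}
\end{equation}
where the factor $1+O(w^{-1})$ depends on $t$ only.

Fix $\psi\in C_c^\infty(\R)$ with $\psi(0)=1$, and let $\psi_b(y)=\psi(y/b)$. With $e=\xi^\perp/|\xi|$ define
\[
\mathcal J(t,\xi)=\int\psi_b\,t\,e_i\widehat{\mathcal T^{0i}}(t,\xi,y)\dd y.
\]
The term $P_*$ does not contribute to $\partial_t\mathcal J$, because $e\cdot\xi=0$. By \eqref{cons}, \eqref{exp}, \eqref{Zhat} and $s\bar h\approx\bT$,
\[
|\partial_s\mathcal J(s,\xi)|\le Cw^{-1/2}\big(|\xi|b^{1/2}+s^{-1}b^{-1/2}\big),\qquad t_0\le s\le t,\quad|\xi|\le1/d(t).
\]
Lemma \ref{Lbg} then gives
\[
|\mathcal J(t,\xi)-\mathcal J(t_0,\xi)|\le C|\xi|d(t)b^{1/2}+Cb^{-1/2}.
\]
Since $W_0\in L^1(\R^3)$, we have $\mathcal J(t_0,\xi)-e\cdot\mathcal P\to0$ as $b\to\infty$ and $\xi\to0$. We fix $b$ large and then $\varrho\in(0,1)$ small. For all large $t$ and $|\xi|\le\varrho/d$ we get $|\mathcal J(t,\xi)-e\cdot\mathcal P|\le|\mathcal P|/8$. Moreover, by \eqref{exp}, \eqref{up} and \eqref{Zhat},
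\[
\mathcal J=t\bar h\int\psi_b\,e\cdot\hat v\dd y+O(w^{-1/2}).
\]
Therefore, for large $t$,
\begin{equation}\label{sector}
\re\int\psi_b\,e\cdot\hat v(t,\xi,y)\dd y\ge\frac c{\bT}\qquad\text{if }d(t)\,\xi\in\Omega,
\end{equation}
where $\Omega=\{\xi:\ 0<|\xi|<\varrho,\ e\cdot\mathcal P>|\mathcal P|/2\}$.

Take $0\le\chi_0\in C_c^\infty(\Omega)$, not identically zero. We multiply \eqref{sector} by $\chi_0(d(t)\xi)$ and integrate in $\xi$. With the Schwartz function $\Psi(x)=\int \exp(-ix\cdot\xi)\chi_0(\xi)e(\xi)\dd\xi$, H\"older's inequality gives
\[
\frac ct=\frac c{\bT d^2}\le\Big|\iint d^{-2}\psi_b(y)\,\Psi(x/d)\cdot v\dd x\dd y\Big|\le Cd^{-2/p}\|v\|_{L^p}.
\]
Finally, regarding $e$ and $\xi$ as vectors of $\R^3$, we have $e\cdot\widehat{\langle\nabla v\rangle}\xi=\frac i2|\xi|^2e\cdot\hat v$. On the support of $\chi_0(d(t)\,\cdot)$ we have $|\xi|\approx1/d$. So the same integral is also bounded by $Cd^{1-2/p}\|\langle\nabla v\rangle\|_{L^p}$.
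\end{proof}

Lemma \ref{Llow} contains the lower bound for $v$. Since $\nu/d\approx w^{-1/2}$ and $N-1\ge2$, Lemma \ref{Llow}, \eqref{NS} and \eqref{sob} give
\[
\|Z_\pi\|_{L^p}\ge d^{2/p}t^{-1}\big(cw^{-1/2}-Cw^{-1}\big).
\]
As $w\to\infty$, this proves part ii) and completes the proof of Theorem \ref{T2}.\qed

\end{document}
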